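\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newcommand{\mc}{\mathcal}
\newcommand{\scr}{\mathscr}
\newcommand{\wtd}{\widetilde}
\newcommand{\ovl}{\overline}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{Fusion rules of the Virasoro nets at strong coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We compute the Connes fusion of any two irreducible representations of the Virasoro net in the strongly coupled range $1<c\leq25$. The product of two non-vacuum sectors is the multiplicity-free direct integral of all sectors with $h\geq(c-1)/24$, with respect to Lebesgue measure, plus at most one explicit discrete summand. The proof also applies to $c>25$, where there are finitely many discrete summands, so the fusion rules are determined for every $c>1$. As an application, the representation categories with $1<c\leq25$ all have the same fusion rules but are pairwise inequivalent as braided categories.

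Our main tool is the Connes categorical extension. We use it to multiply smeared primary fields without assuming energy bounds for them, and we show that the products generate the fusion. This reduces the problem to the spectral measure of the vacuum conformal block, which we determine from the BPZ equation.
\end{abstract}

\section{Introduction}

\subsubsection*{Backgrounds}

Every conformal net contains a Virasoro net $\mc A_c$. For $c<1$ the fusion rules of $\mc A_c$ are known \cite{Loke94,KL04}, and its semisimple modules form the same braided tensor category as the modules of the corresponding VOA \cite{Gui21}. For $c>1$ the irreducible $\mc A_c$-modules are the lowest weight representations $\mc H_h$, $h\geq0$ \cite{BS90,Car04,Wei17}. How their products decompose is an old question. Partial information on fusion and statistical dimensions is given in \cite{Reh94,Car04}; see also the introduction of \cite{Wei17}.

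The expected answer comes from Liouville theory. Write
\[
c=1+6Q^2,\qquad Q=b+b^{-1}>0,
\]
with $0<b\leq1$ if $c\geq25$ and $|b|=1$ if $1<c<25$. For $c>25$, Teschner \cite{Tes01,Tes08} sketched how Connes fusion should be governed by the fusion kernel of \cite{PT99}. The crossing kernel of the vacuum block, including its discrete terms, was worked out at a physical level of rigor in \cite{CGMP19}. Mar\'in-Salvador \cite{Mar26} recently computed the first representation category of a net in which products of irreducibles are direct integrals, that of the $\mathbb Z_2$-orbifold of the Heisenberg net. He records the Virasoro case as conjectural.

The closest rigorous results concern other objects. The fusion transformation of conformal blocks is obtained from probabilistic Liouville theory in \cite{GRW26,BGKRX26}. Representations of a quantum group, parametrized like the $\mc H_h$, are constructed in \cite{Maz26}. These works do not compute Connes fusion, and they need $b$ to be real. Our main interest is the strongly coupled range $1<c\leq 25$, which they leave out.

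\subsubsection*{Main results}

Any $h>0$ can be written as $\alpha(Q-\alpha)$ with $\alpha\in(0,Q/2)\cup(Q/2+i\mathbb R)$. We then write $\mc H[\alpha]=\mc H_h$.

\begin{thm}\label{main}
Let $\alpha_1,\alpha_2\in(0,Q/2)\cup(Q/2+i\mathbb R)$. Then
\[
\mc H[\alpha_1]\boxtimes\mc H[\alpha_2]\simeq\int^\oplus_{[(c-1)/24,\,\infty)}\mc H_h\,dh\ \oplus\ \mc H_{\mathrm{disc}},
\]
where $\mc H_{\mathrm{disc}}$ is given as follows.
\begin{enumerate}
\item[(a)] If $1<c\leq25$, it is $\mc H[\alpha_1+\alpha_2]$ when $\re(\alpha_1+\alpha_2)<Q/2$, and zero otherwise.
\item[(b)] If $c>25$, it is the direct sum of the $\mc H[\alpha_1+\alpha_2+jb]$ over the integers $j\geq0$ with $\re(\alpha_1+\alpha_2+jb)<Q/2$.
\end{enumerate}
Moreover, the braiding of $\mc H_{h_1}\boxtimes\mc H_{h_1}$ acts on the component $\mc H_h$ as $e^{i\pi(h-2h_1)}$.
\end{thm}

\begin{co}\label{cor}
For $1<c\leq25$ the fusion rules of $\mc A_c$, written in the variable $h/Q^2$, do not depend on $c$. The braided $C^*$-tensor categories $\Rep(\mc A_c)$, $1<c\leq25$, are pairwise inequivalent.
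\end{co}

We do not compute the associativity isomorphisms.

\subsubsection*{Categorical extensions without energy bounds}

Gui \cite{Gui21} showed that Connes fusion is encoded by left and right operators $L,R$ that commute adjointly and are conformally covariant. He identified these with smeared intertwining operators of a VOA, using energy bounds. Here no VOA tensor category is available for comparison, so we go in the other direction. We construct only the primary fields $\mc H_0\to\mc H_h$, and use $L$ and $R$ to multiply them inside the unknown fusion product. Locality shows that the inner products of the resulting vectors are given by the vacuum block. Covariance gives Ward identities. The delicate point is that these vectors generate the whole fusion product, and here a noncommutative H\"older inequality replaces the energy bounds.

The outcome is that $\mc H_{h_1}\boxtimes\mc H_{h_2}\simeq\int^\oplus\mc H_h\,d\mu(h)$, where the positive measure $\mu$ expands the vacuum block in the crossed channel. To find $\mu$ we insert a degenerate field, following the idea of \cite{Tes95}. That method usually assumes an analytic spectral density, whereas we know only that $\mu$ is a measure. We prove the analyticity, and then show that $\mu$ is proportional to the measure predicted in \cite{CGMP19}.

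\subsubsection*{Outline of the paper}

Chapter 2 recalls the Connes categorical extension and constructs the vacuum blocks. Chapter 3 reduces Connes fusion to the measure $\mu$. In chapter 4 we derive a linear relation for $\mu$, and in chapter 5 we solve it.

\section{Virasoro nets and conformal blocks}

We fix $c>1$ and $h_1,h_2>0$. Inner products are antilinear in the second variable. Put
\[
h(\lambda)=Q^2/4-\lambda^2,\qquad h_j=h(\lambda_j),\qquad \lambda_j\in[0,Q/2)\cup i\mathbb R_{>0},\qquad \alpha_j=Q/2-\lambda_j .
\]
The \textbf{Kac weights} are the numbers $h((rb+sb^{-1})/2)$ with integers $r,s\geq1$. None is a positive real number.

\subsection{The Connes categorical extension}

Let $V_h$ be the irreducible unitary Virasoro module with unit lowest weight vector $v_h$, let $\mc H_h$ be its completion, and put $\Omega=v_0$. For a real vector field $X=\sum X_ne^{in\theta}\partial_\theta$, the operator $T(X)=\sum X_nL_n$ is essentially self-adjoint, and $e^{iT(X)}$ preserves smooth vectors. The algebra $\mc A(I)=\mc A_c(I)$ on $\mc H_0$ is generated by the $e^{iT(X)}$ with $X$ supported in $I$. We use the following facts.
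\begin{itemize}
\item Each $\mc H_h$ is an $\mc A$-module in which $e^{iT(X)}$ acts as $e^{iT(X)}$, and $v_h$ is cyclic for every $\mc A(I)$ \cite{BS90,Wei17}.
\item Every separable $\mc A$-module is a direct integral of irreducible ones \cite[proposition 56]{KLM01}, and every irreducible one is some $\mc H_h$ \cite{Wei06}, \cite[proposition 2.1]{Car04}.
\end{itemize}
A \textbf{word} $\gamma$ is a finite sequence of real vector fields $X$, each supported in some interval. It acts on any module by the product $U(\gamma)$ of the $e^{iT(X)}$, and on $\mathbb R$ by the product of the lifted flows. Words generate the universal cover of $\mathrm{Diff}^+(S^1)$ \cite[remark 2.5]{Gui21}.

We regard arg-valued intervals as intervals in $\mathbb R$. Thus $\wtd I$ is anticlockwise to $\wtd J$ if $\wtd I\times\wtd J$ lies in
\[
\mc U=\{(\theta_1,\theta_2):\theta_2<\theta_1<\theta_2+2\pi\}.
\]
For $a\in\Hom_{\mc A(I^c)}(\mc H_0,\mc H_{h_1})$ and $a'\in\Hom_{\mc A(J^c)}(\mc H_0,\mc H_{h_2})$, write $L(a)=L(a\Omega,\wtd I)$ and $R(a')=R(a'\Omega,\wtd J)$ for the left and right operators of \cite{Gui21}. Put $\mc K=\mc H_{h_1}\boxtimes\mc H_{h_2}$. The following is contained in \cite[theorems 3.4, 3.5 and lemma 6.1]{Gui21}.

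\begin{thm}\label{gui}
Let $\wtd I$ be anticlockwise to $\wtd J$. The bounded operator $L(a)R(a'):\mc H_0\to\mc K$ is unchanged when the intervals are enlarged, and it is unitary if $a,a'$ are unitary. Moreover:
\begin{enumerate}
\item[(a)] $\bk{L(a)R(a')v|L(d)R(d')v'}=\bk{d^*av|a'^*d'v'}$.
\item[(b)] For $U=U(\gamma)$, we have $UL(a)R(a')U^*=L(UaU^*)R(Ua'U^*)$, with intervals $\gamma\wtd I,\gamma\wtd J$ on the right.
\item[(c)] The braiding $\mathbb B$ sends $L(a)R(a')\Omega$ to $L(a')R(a)\Omega$, formed with the intervals $\wtd J+2\pi,\wtd I$.
\end{enumerate}
\end{thm}

\subsection{The vacuum channel}

A function of $z_1,\dots,z_k$ with values in the algebraic completion of a module satisfies the \textbf{Ward identities} with weights $\Delta_j$ if, for $n\geq-1$, the operator $L_n$ acts on it as
\[
\mc L_n=\sum_j\big(z_j^{n+1}\partial_j+(n+1)\Delta_jz_j^n\big).
\]
Let $\beta\in\{b,b^{-1}\}$. A field $\psi$ of weight $h_\psi=-\frac12-\frac34\beta^2$ is \textbf{degenerate} if its descendant under $L_{-1}^2+\beta^2L_{-2}$ vanishes.

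\begin{lm}\label{ope}
Let $\alpha^1,\dots,\alpha^k$ be complex charges with sum $Q$. There is a series $\Xi=\sum_{N\geq0}\Xi_N(z_1,\dots,z_k)$ with $\Xi_0=\Omega$, where $\Xi_N$ is a homogeneous polynomial of degree $N$ with values in level $N$ of $V_0$, such that
\[
\prod_{i<j}(z_i-z_j)^{-2\alpha^i\alpha^j}\,\Xi
\]
satisfies the Ward identities with weights $\alpha^j(Q-\alpha^j)$. A field of charge $-\beta/2$ is degenerate, and merging two points adds their charges in $\Xi$. Locally uniformly in $c$ and the charges,
\begin{equation}\label{opebound}
\|\Xi_N\|\leq C(1+N)^C\max_j|z_j|^N .
\end{equation}
\end{lm}

\begin{proof}
Let $F$ be the Heisenberg vacuum module, with $[a_m,a_n]=m\delta_{m,-n}$, $a_n^*=a_{-n}$, and Sugawara operators $L^F_n$. Put $\kappa=Q/\sqrt2$. The operators $L_n^F+i\kappa(n+1)a_n$ have central charge $c$ and define a graded homomorphism $\iota:V_0\to F$.

Step 1. We show that $\iota$ is a contraction. We use the singular realization of \cite{BS90}, in the algebraic form of \cite{CTW23}. Conjugation by $E=\exp(2i\kappa\sum_{n>0}a_n/n)$ turns the operators above into
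\[
\wtd L_n=L_n^F+i\kappa(n+1)a_n+2i\kappa\sum_{m>n}a_m .
\]
By inspection, $\wtd L_n-\wtd L_0$ is the formal adjoint of $\wtd L_{-n}-\wtd L_0$. So $L_n-L_0$ and $L_{-n}-L_0$ are adjoint for the form $\bk{E\iota u|E\iota v}$ on $V_0$.

These operators generate $V_0$ from $\Omega$. Hence the form is determined by $\epsilon(v)=\bk{E\iota v|\Omega}$. Since $(L_{-1}-L_0)\Omega=0$, we have $\epsilon(L_0v)=\epsilon(L_1v)$. Level $1$ of $V_0$ is zero, so by induction $\epsilon$ vanishes on all positive levels. Thus $E\iota$ is isometric. For homogeneous $v$, the vector $\iota v$ is the top level component of $E\iota v$, so $\|\iota v\|\leq\|v\|$.

Step 2. Put $s_n=i\sqrt2\sum_j\alpha^jz_j^n$. Using the symmetric bilinear forms of $V_0$ and $F$, define $\Xi$ by
\[
(\Xi,v)=\Big(\exp\Big(\sum_{n>0}s_na_{-n}/n\Big)\Omega,\ \iota v\Big).
\]
The transposed Virasoro action on $F$ is the Feigin--Fuchs action on the Fock module of charge $Q$. Up to the stated prefactor, the exponential is the product of the Coulomb gas vertex operators of charges $\alpha^j$ applied to the vacuum. These are primary of weights $\alpha^j(Q-\alpha^j)$, and are degenerate for charge $-\beta/2$ \cite[chapter 9]{DMS97}. This gives the algebraic assertions. The squared norms of the homogeneous parts of the exponential have generating function $\exp(\sum|s_n|^2t^n/n)$. With step 1 this gives \eqref{opebound}.
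\end{proof}

Pairing $\Xi(z_1,\dots,z_k)$ with a second such vector $\Xi(1/w_1,1/w_2)$, and including the usual prefactors, gives a \textbf{vacuum block}. It is M\"obius covariant by the Ward identities. By \eqref{opebound} it converges for $|z_j|<1\leq|w_i|$. We transport the disc to the right half-plane, and put the second pair at $0,\infty$ with weights $h_2,h_2$. We need two cases.

Charges $(\alpha_1,Q-\alpha_1)$ at $(z,1)$ give $\mc G(z)$. The function $(1-z)^{2h_1}\mc G(z)$ is holomorphic for $\re z>0$ and equals $1$ at $z=1$. By \eqref{opebound}, $\mc G(z)$ is continuous in $(c,h_1,h_2)$.

Charges $(\alpha_1+\beta/2,-\beta/2,Q-\alpha_1)$ at $(z,y,1)$ give $\Psi(y,z)$. Put
\[
h_a=h(\lambda_1-\beta/2),\qquad e=\beta(\alpha_1+\beta/2),\qquad e_\pm=\beta(Q/2\pm\lambda_1).
\]
For $0<z<1$, the function $(y-z)^{-e}(1-y)^{-e_+}\Psi$ is holomorphic in $\re y>0$, and
\begin{equation}\label{init}
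\Psi(y,z)=(y-z)^e\big(\mc G(z)+O(y-z)\big).
\end{equation}
Degeneracy gives the BPZ equation $\mc P\Psi=0$ \cite{BPZ84}, where
\begin{align*}
\mc P={}&\beta^{-2}\partial_y^2-\Big(\frac1y+\frac1{y-1}\Big)\partial_y+\frac{z(z-1)}{y(y-1)(y-z)}\partial_z\\
&+\frac{h_2}{y^2}+\frac{h_a}{(y-z)^2}+\frac{h_1}{(y-1)^2}-\frac{h_a+h_1+h_\psi}{y(y-1)} .
\end{align*}
The exponents of $\mc P$ at $y=1$ are $e_+$ and $e_-$. The absence of $e_-$ from $\Psi$ is what will determine the fusion rules.

\subsection{The direct channel}\label{direct}

For $h>0$ there is a unique solution
\[
W_h(z_1,z_2)=(z_1-z_2)^{h-h_1-h_2}\sum_{n\geq0}W_{h,n}(z_1,z_2),\qquad W_{h,0}=v_h,
\]
of the Ward identities with weights $h_1,h_2$, where $W_{h,n}$ is a homogeneous polynomial of degree $n$ with values in level $n$ of $V_h$. For $h=0$ it exists exactly when $h_1=h_2$. The four-point block is the formal series
\[
\mc F_h(z)=z^{h-h_1-h_2}\sum_nc_n(h)z^n,\qquad c_n(h)=\|W_{h,n}(1,0)\|^2 .
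\]
For $h>0$, each $c_n$ is a rational function with poles only at Kac weights.

For a positive measure $\mu$ on $[0,\infty)$, let $\sigma_\mu$ be the sum over $n$ of the translates of $c_n\mu$ by $n$. Then
\begin{equation}\label{laplace}
\int\mc F_h(z)\,d\mu(h)=z^{-h_1-h_2}\int z^w\,d\sigma_\mu(w).
\end{equation}
Since $c_0=1$, a locally finite $\sigma_\mu$ determines $\mu$ successively on $[0,1),[1,2),\dots$.

Decompose $V_h$ under $\mathfrak{sl}_2$. The component of $W_h$ of lowest weight $h+n$ is the $\mathfrak{sl}_2$ two-point vector tensored with a vector in the multiplicity space, say of squared norm $w_n(h)$. Hence $\mc F_h=\sum_nw_n(h)G_{h+n}$, where
\[
G_k(q)=q^{k-h_1-h_2}\,{}_2F_1(k+h_1-h_2,k+h_1-h_2;2k;q)
\]
has nonnegative coefficients. (For $k=0$ the last factor is $1$.) By M\"obius covariance, the inner product of these components at points $(z_1,z_2)$ and $(z_1',z_2')$ of the bidisc is $w_n(h)\,\mathfrak p\,G_{h+n}(q)$. Here
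\begin{equation}\label{prefactor}
q=\frac{(z_1-z_2)(\ovl{z_1'}-\ovl{z_2'})}{(1-z_1\ovl{z_2'})(1-z_2\ovl{z_1'})},\qquad
\mathfrak p=(1-q)^{2h_1}\prod_{j=1,2}(1-z_j\ovl{z_j'})^{-2h_j}.
\end{equation}

\section{Connes fusion and conformal blocks}

\subsection{Primary fields}

Fix $h>0$. Words act on $f\in C_c^\infty(\mathbb R)$ by $(\gamma f)(\gamma\theta)=\gamma'(\theta)^{h-1}f(\theta)$. Put $\hat f(w)=\int f(\theta)e^{iw\theta}d\theta$ and
\[
\xi(f)=\sum_{n\geq0}\hat f(h+n)\frac{L_{-1}^nv_h}{n!},\qquad S_h(\theta)=\sum_{n\geq0}\frac{(2h)_n}{n!}e^{i(h+n)\theta}.
\]
With the two-point vector $\Xi$ of weights $h,h$, define
\[
\Xi(f,f')=\iint\ovl{f(\theta)}f'(\theta')\,S_h(\theta'-\theta)\,\Xi(e^{i\theta},e^{i\theta'})\,d\theta\,d\theta' .
\]
At level $N$ only products $\ovl{\hat f(w)}\hat f'(w+N)$ occur, and by \eqref{opebound} their coefficients grow polynomially. So $\Xi(f,f')$ is a smooth vector. For supports in a fixed bounded set, each of its Sobolev norms is bounded by a product of $C^l$ norms of $f$ and $f'$.

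Let $\scr D$ be the span of the vectors $U(\gamma)\Omega$. It is dense in $\mc H_0$.

\begin{pp}\label{field}
The formula $\phi(f)U(\gamma)\Omega=U(\gamma)\xi(\gamma^{-1}f)$ defines a preclosed operator $\scr D\to\mc H_h$. It satisfies $U(\gamma)\phi(f)U(\gamma)^*=\phi(\gamma f)$ and
\begin{equation}\label{square}
\phi(f)^*\phi(f')U(\gamma)\Omega=U(\gamma)\Xi(\gamma^{-1}f,\gamma^{-1}f').
\end{equation}
If $f$ is supported in $\wtd I$, the closure of $\phi(f)$ intertwines the actions of $\mc A(I^c)$.
\end{pp}

\begin{proof}
We first prove
\begin{equation}\label{star}
\bk{U(\gamma)\xi(\gamma^{-1}f)|\xi(f')}=\bk{U(\gamma)\Omega|\Xi(f,f')}
\end{equation}
by a cancellation argument borrowed from \cite{Wei17}. Consider the Heisenberg vertex operator of weight $h$ from $F$ to a unitary Fock module $F'$, at central charge $1$. Its smeared fields are energy bounded \cite[chapter VI]{TL04}, \cite[section 5.2]{Gui21}. So their commutation relations with $T(X)$ integrate on smooth vectors to covariance under words. This gives the analogue of \eqref{star} in $F'$ and $F$, with $\Xi$ replaced by the normal ordered product $\Xi^F$ of the vertex operator and its adjoint.

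Put $n(\gamma)=\bk{U(\gamma)\Omega|\Omega}_{\mc H_0}$ and $n^F(\gamma)=\bk{U(\gamma)\Omega|\Omega}_F$. The lowest weight vectors of $F\otimes\mc H_h$ and $F'\otimes\mc H_0$ generate isomorphic modules for the diagonal Virasoro algebra. So $n^F(\gamma)$ times the left side of \eqref{star} equals $n(\gamma)$ times its Heisenberg analogue.

In $F\otimes\mc H_0$, the vectors $\Omega\otimes\Xi$ and $\Xi^F\otimes\Omega$ obey the same diagonal Ward identities and have the same vacuum component. Hence they have the same projection onto the diagonal module generated by $\Omega\otimes\Omega$. So the right sides are related in the same way. Finally $n^F(\gamma)\neq0$, because $U(\gamma)\Omega\in F$ is a Gaussian vector \cite{Seg81}. This proves \eqref{star}.

Now \eqref{star} says that $U(\gamma)\xi(f')\mapsto U(\gamma)\Xi(\gamma^{-1}f,f')$ is a formal adjoint of $\phi(f)$. Both spanning families are total, so both maps are well defined and preclosed, and \eqref{square} holds. Covariance holds by definition. Words supported in $I^c$ fix $f$ and generate $\mc A(I^c)$, which gives the last claim.
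\end{proof}

\subsection{Products of primary fields}

Let $\wtd I$ be anticlockwise to $\wtd J$, and take $f\in C_c^\infty(\wtd I)$, $g\in C_c^\infty(\wtd J)$. Let $A,B$ be the closures of $\phi(f),\phi(g)$ for the weights $h_1,h_2$. By Haag duality, the spectral projections $p_n=1_{[0,n]}(A^*A)$ and $p_m'=1_{[0,m]}(B^*B)$ lie in $\mc A(I)$ and $\mc A(J)$. By theorem \ref{gui}(a), the limit
\[
\Phi(f,g)v=\lim_{n,m\to\infty}L(Ap_n)R(Bp_m')v
\]
exists on the domain of the self-adjoint product $|A||B|$, and has norm $\||A||B|v\|$. This domain contains $\scr D(A^*A)\cap\scr D(B^*B)$, hence it contains $\scr D$.

Let $A',B'$ correspond to $f',g'$ in the same intervals. For $v,v'\in\scr D$ we have
\begin{equation}\label{IP}
\bk{\Phi(f,g)v|\Phi(f',g')v'}=\bk{A'^*Av|B^*B'v'} .
\end{equation}
Indeed, in theorem \ref{gui}(a) first remove the cutoffs on $A,B'$ and then those on $A',B$, using \eqref{square}. It follows that $\Phi(f,g)\Omega$ is bilinear and continuous in $f,g$. It defines a $\mc K$-valued distribution $\Phi(\theta_1,\theta_2)$ on $\mc U$. By theorem \ref{gui}(b),
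\begin{equation}\label{cov}
U(\gamma)\Phi(f,g)v=\Phi(\gamma f,\gamma g)U(\gamma)v .
\end{equation}

Write $\mc K=\int^\oplus_{\mc X}\mc H_{h(x)}dx$. Call a vector \textbf{finite} if it is a finite sum of sections $\chi(x)L_{-n_1}\cdots L_{-n_r}v_{h(x)}$, where $\chi\in L^2(\mc X)$ and $h$ is bounded on the support of $\chi$.

\begin{lm}\label{ward}
Put $z_j=e^{i\theta_j}$. Tested against finite vectors, $z_1^{-h_1}z_2^{-h_2}\Phi(\theta_1,\theta_2)$ satisfies the Ward identities with weights $h_1,h_2$.
\end{lm}

\begin{proof}
Let $\gamma_t$ be the word $(tX)$, and put $v_t=U(\gamma_t)\Omega$. By \eqref{square}, $v_t$ is differentiable in the graph norms of $A^*A$ and $B^*B$. Since $\||A||B|v\|^2\leq\|A^*Av\|\|B^*Bv\|$, it is also differentiable in the graph norm of $|A||B|$. Differentiate
\[
U(\gamma_t)\Phi(\gamma_t^{-1}f,\gamma_t^{-1}g)\Omega=\Phi(f,g)v_t
\]
at $t=0$, against a finite vector. We get, weakly,
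\[
iT(X)\Phi(f,g)\Omega=\Phi(X\cdot f,g)\Omega+\Phi(f,X\cdot g)\Omega+i\Phi(f,g)T(X)\Omega,
\]
where $X\cdot f=-X\partial f+(h_1-1)(\partial X)f$, and similarly for $g$. By linearity and a partition of unity this holds for $X=e^{in\theta}\partial_\theta$. For $n\geq-1$ the last term vanishes, and what remains is the Ward identity.
\end{proof}

\subsection{Density}

\begin{pp}\label{dense}
The vectors $\Phi(f,g)\Omega$ generate $\mc K$ as an $\mc A$-module.
\end{pp}

\begin{proof}
Let $\chi$ be orthogonal to the submodule they generate. By \eqref{cov}, $\chi$ is orthogonal to every $\Phi(f,g)\scr D$. Take $J=I^c$ and $M=\mc A(I)$, so that $M'=\mc A(J)$. Choose unitaries $u\in\Hom_{M'}(\mc H_0,\mc H_{h_1})$ and $u'\in\Hom_M(\mc H_0,\mc H_{h_2})$. Put
\[
\zeta=(L(u)R(u'))^*\chi,\qquad a_n=u^*Ap_n\in M,\qquad a_n'=u'^*Bp_n'\in M' .
\]
By theorem \ref{gui}(a), $L(Ap_n)R(Bp'_n)=L(u)R(u')a_na_n'$. Hence $\bk{a_na_n'v|\zeta}\to0$ for $v\in\scr D$. We must show that $\zeta=0$.

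Step 1. We use the Haagerup spaces $L^p(M)$ \cite{Ter81}. Identify $\mc H_0=L^2(M)$ and $\Omega=\rho^{1/2}$, with $M'$ acting by right multiplication. Let $\Delta$ and $\sigma_t$ be the modular operator and group. For $d=(a_n-a_m)^*(a_n-a_m)$ we have
\[
\|(a_n-a_m)\rho^{1/4}\|_4^2=\|\Delta^{1/4}d\,\Omega\|\leq\|d\,\Omega\|=\|(p_n-p_m)A^*A\Omega\| .
\]
So $a_n\rho^{1/4}$ converges in $L^4(M)$ to some $\mathsf a$, and $\mathsf a\rho^{1/4}=u^*\xi(f)$. Likewise, if $a_n'$ is right multiplication by $d_n$, then $\rho^{1/4}d_n\to\mathsf a'$ in $L^4(M)$, and $\rho^{1/4}\mathsf a'=u'^*\xi(g)$. By H\"older's inequality,
\begin{equation}\label{holder}
a_na_n'\Delta^{1/4}y\Omega=a_n\rho^{1/4}y\rho^{1/4}d_n\longrightarrow\mathsf ay\mathsf a'\qquad(y\in M).
\end{equation}

Step 2. We show that the normal functional $\varpi(y)=\bk{\mathsf ay\mathsf a'|\zeta}$ is zero. Let $y=U(\gamma)$ with $\gamma$ supported in $I$. By the Bisognano--Wichmann theorem, $\Delta^{it}$ represents a dilation, so $\Delta^{it}y\Omega\in\scr D$. Dilation increases the $C^l$ norms of $f,g$ at most exponentially. So \eqref{square} and \eqref{IP} give $\|a_na_n'\Delta^{it}y\Omega\|\leq Ce^{C|t|}$, uniformly in $n$. For real $\tau$,
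\[
\int e^{-(t-\tau)^2}\Delta^{it}y\Omega\,dt=\Delta^{1/4}\int e^{-(t-\tau-i/4)^2}\sigma_t(y)\Omega\,dt .
\]
Apply $a_na_n'$ and pair with $\zeta$. Dominated convergence and \eqref{holder} give
\[
\int e^{-(t-\tau-i/4)^2}\varpi(\sigma_t(y))\,dt=0\qquad(\tau\in\mathbb R).
\]
The Gaussian has a nowhere vanishing Fourier transform, so $\varpi(y)=0$ by Wiener's theorem. Such $y$ span a weakly dense $*$-subalgebra of $M$, so $\varpi=0$.

Step 3. Thus $\mathsf a'\zeta^*\mathsf a=0$. Therefore $(u'^*\xi(g))\,\zeta^*\,(u^*\xi(f))=0$, as measurable operators, for all $f,g$. A boundary value of a holomorphic function cannot vanish on an arc unless it is zero. So the closed span of the $\xi(f)$, $f\in C_c^\infty(\wtd I)$, contains $v_{h_1}$, which is cyclic for $M'$. Hence the left supports of the $u^*\xi(f)$ have supremum $1$. The same holds for the right supports of the $u'^*\xi(g)$. So $\zeta=0$.
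\end{proof}

\subsection{Decomposition of the fusion product}

\begin{thm}\label{reduction}
There is a nonzero locally finite positive measure $\mu$ on $[0,\infty)$, with $\mu(\{0\})=0$ if $h_1\neq h_2$, such that
\begin{equation}\label{crossing}
\mc K\simeq\int^\oplus\mc H_h\,d\mu(h),\qquad \mc G(z)=\int\mc F_h(z)\,d\mu(h)\quad(0<z<1).
\end{equation}
If $h_1=h_2$, the braiding is multiplication by $e^{i\pi(h-2h_1)}$.
\end{thm}

\begin{proof}
Step 1. Let $P$ be the coefficient of $v_{h(x)}$ in $z_1^{-h_1}z_2^{-h_2}\Phi$. On each set $\{h(x)\leq N\}$ it is an $L^2$-valued distribution on $\mc U$. By lemma \ref{ward}, $\mc L_{-1}P=0$ and $\mc L_0P=h(x)P$. Since $z_1\neq z_2$, these equations determine both partial derivatives. Hence $P=m(x)(z_1-z_2)^{h(x)-h_1-h_2}$, with $m$ square integrable on these sets. The other Ward identities then give
\begin{equation}\label{Phi}
\Phi(\theta_1,\theta_2)(x)=m(x)\,z_1^{h_1}z_2^{h_2}\,W_{h(x)}(z_1,z_2).
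\end{equation}
Where $h(x)=0$, the identity $\mc L_1P=0$ gives $(h_1-h_2)m(x)=0$.

Let $\mu$ be the image of $|m(x)|^2dx$ under $h$. The map $\eta\mapsto m(x)\eta(h(x))$ is an isometric homomorphism $\int^\oplus\mc H_h\,d\mu\to\mc K$. Its range contains all $\Phi(f,g)\Omega$, so it is onto by proposition \ref{dense}.

Step 2. We compute $\bk{\Phi(f,g)\Omega|\Phi(f',g')\Omega}$ in two ways. Take nonnegative test functions whose supports are ordered as $\theta_2<\theta_2'<\theta_1'<\theta_1$, with the differences $\theta_j-\theta_j'$ small. In \eqref{prefactor} we then have $q\in(0,1)$ close to $1$. The factor $\mathfrak p\prod_jz_j^{h_j}\ovl{z_j'^{h_j}}$ is nowhere zero and has constant phase.

By \eqref{IP}, the inner product is $\bk{\Xi(f',f)|\Xi(g,g')}$. Summing over levels by Abel's method, this is the integral of the test functions against that factor times $\mc G(q)$. By \eqref{Phi} and section \ref{direct}, it is also obtained by replacing $\mc G$ with $\int\sum_nw_n(h)G_{h+n}\,d\mu$. All terms have the same phase, so Tonelli's theorem applies. Thus the second identity of \eqref{crossing} holds for almost all $z$ close to $1$. By \eqref{laplace} and analyticity it holds on $(0,1)$.

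Step 3. Let $h_1=h_2$. Translating $g$ by $2\pi$ multiplies $\phi(g)$ by $e^{2\pi ih_1}$. So theorem \ref{gui}(c) gives $\mathbb B\Phi(\theta_1,\theta_2)=e^{-2\pi ih_1}\Phi(\theta_2+2\pi,\theta_1)$. The lowest weight component of \eqref{Phi} is
\[
m(x)\,e^{ih(\theta_1+\theta_2)/2}\big(2i\sin\tfrac{\theta_1-\theta_2}2\big)^{h-2h_1},
\]
and the substitution multiplies it by $e^{i\pi h}$.
\end{proof}

\section{A relation for the spectral measure}

Call the parameters \textbf{generic} if $b,b^{-1},\lambda_1,\lambda_2$ are linearly independent over $\mathbb Q$. Generic parameters are dense, and they have $h_1\neq h_2$ and $c\neq25$. We assume genericity until section \ref{final}. Fix $\beta\in\{b,b^{-1}\}$.

By \eqref{laplace} and \eqref{crossing}, $\mc G(e^{-s})$ is holomorphic for $\re s>0$, and $\sigma_\mu$ is locally finite. Below, $N$ is a large integer. Constants denoted by $C$ are independent of $N$, while constants implicit in $O(\cdot)$ may depend on $N$.

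\subsection{Two estimates for the BPZ equation}

Put $z=e^{-s}$ and $y=e^{t-s}$. Then
\begin{equation}\label{heat}
\beta^2y^2\mc P=\partial_t^2-A_1\partial_t-A_2\partial_s-A_3 ,
\end{equation}
where the $A_i$ are rational in $y$ and $z/y=e^{-t}$, with poles only at $y=1$ and $e^{-t}=1$. Near $t=0$, conjugation by $t^e$ and multiplication by $t$ turn \eqref{heat} into
\[
\mc Q=t\partial_t^2+\delta\partial_t-B_1t\partial_t-B_2\partial_s-B_3,\qquad\delta=2\beta\alpha_1\notin\mathbb Z .
\]
The $B_i$ are holomorphic and bounded for $|t|<1$, $\re s>2$. The first lemma is a special case of the Fuchsian Cauchy problem of \cite{BG73}.

\begin{lm}\label{fuchs}
There is $t_0>0$ with the following property. Let $\re s_0>3$, and let $g_0(s)$ and $R(t,s)$ be holomorphic and bounded for $|t|<1$, $|s-s_0|<1$. Then $\mc Qg=R$, $g(0,s)=g_0(s)$ has a unique holomorphic solution for $|t|<2t_0$, $|s-s_0|<\frac12$. It satisfies $|g|\leq C(\sup|g_0|+\sup|R|)$.
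\end{lm}

\begin{proof}
Write $g=\sum g_j(s)t^j$. The equation expresses $j(j-1+\delta)g_j$ through a Taylor coefficient of $R$ and the functions $ig_i,g_i',g_i$ for $i<j$, with bounded coefficients. The norms $\|u\|_j=\sup(1-|s-s_0|)^j|u(s)|$ satisfy Nagumo's inequality $\|u'\|_{j+1}\leq3(j+1)\|u\|_j$. Hence
\[
\|g_j\|_j\leq C\max\big(\sup|R|,\ \|g_i\|_i\ (i<j)\big).
\]
So these norms grow at most geometrically, and the series converges as claimed.
\end{proof}

Let $S$ be large. Let $t(\tau)$, $0\leq\tau\leq\ell$, be the unit speed path that runs along the real axis from $t_0$ to $S-\log2$, and then continues so that $e^{t-S}$ goes twice around the circle $|1-y|=\frac12$. Thus $\ell\leq S+C$. Consider the tube
\[
\mc T=\{(\tau,s):|s-S|<\varepsilon(\ell-\tau)\}.
\]
We fix $\varepsilon\leq\frac18$, independent of $S$, so small that $y=e^{t(\tau)-s}$ stays bounded and away from $1$ on $\mc T$. The $A_i$ are then bounded on $\mc T$, uniformly in $S$.

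\begin{lm}\label{tube}
Let $R$ be bounded and continuous on $\mc T$, and holomorphic in $s$. Prescribe bounded holomorphic values of $G$ and $\partial_tG$ at $\tau=0$. Then $\beta^2y^2\mc PG=R$ has a unique bounded solution along the path that is holomorphic in $s$. If the data and $R$ are bounded by $\Theta$, then $|G|\leq e^{CS}\Theta$.
\end{lm}

\begin{proof}
Integrating twice in $t$ gives the equivalent equation
\[
G(\tau)=G(0)+K(\tau,0)\partial_tG(0)+\int_0^\tau K(\tau,\tau')\,(A_2\partial_sG+A_3G+R)(\tau')\,dt(\tau'),
\]
with $|K(\tau,\tau')|\leq(\tau-\tau')e^{C(\tau-\tau')}$. Let $M(\tau)$ be the supremum of $|G|$ on the disc of $\mc T$ at time $\tau$. For $s$ in that disc, Cauchy's inequality gives $|\partial_sG(\tau',s)|\leq M(\tau')/(\varepsilon(\tau-\tau'))$. The factor $\tau-\tau'$ cancels, and
\[
M(\tau)\leq Ce^{C\tau}\Theta+C\int_0^\tau e^{C(\tau-\tau')}M(\tau')\,d\tau' .
\]
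Gronwall's lemma gives the bound and uniqueness. The same estimate makes the Picard iteration converge.
\end{proof}

Starting from the datum \eqref{init}, these lemmas produce a solution near $t=0$ and on $\mc T$. It agrees with $\Psi$ at $s=S$, by uniqueness in a thinner tube. We again denote it by $\Psi$.

\subsection{Formal solutions}

Put $h=h(\lambda)$, $h^\pm=h(\pm\lambda+\beta/2)$, and
\begin{equation}\label{k}
k(\lambda)=\frac{\Gamma(2\beta\lambda)\,\Gamma(\beta(Q+2\lambda))}{\prod_{\pm,\pm}\Gamma(\beta(Q/2+\lambda\pm\lambda_1\pm\lambda_2))}.
\end{equation}

\begin{lm}\label{formal}
There are formal solutions of $\mc P=0$, termwise meromorphic in $\lambda$, of the form
\[
\mc I_h=z^{h-h_a-h_2-h_\psi}\sum_{n\geq0}z^n\chi_n(y/z),\qquad \mc O_\lambda=z^{h^+-h_a-h_2}\sum_{m\geq0}z^m\varphi_m(y),
\]
with the following properties.
\begin{enumerate}
\item[(a)] Each $(u-1)^{-e}\chi_n(u)$ is holomorphic for $|\log u|<1$. Termwise, $\mc I_h=(y-z)^e(\mc F_h(z)+O(y-z))$.
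\item[(b)] Expanded at $y=0$, the series $\mc O_\lambda$ is $z^{h^+-h_a-h_2}y^{h-h^+-h_\psi}\sum_{m,n\geq0}b_{mn}(z/y)^my^n$. Expanded at $y/z=\infty$, the series $\mc I_h$ equals $\mc O_\lambda+\mc O_{-\lambda}$. For fixed $m$ or fixed $n$, the sum over the other index converges on the unit disc.
\item[(c)] Near $y=1$, each $\varphi_m$ is a sum of convergent series with exponents $e_+$ and $e_-$. The coefficient of $(1-y)^{e_-}$ in $\mc O_\lambda$ is a nonzero constant times $z^{-h_a-h_2}k(\lambda)E_{\lambda+\beta/2}(z)$. Here
\[
E_p(z)=z^{h(p)}\sum_{m\geq0}d_m(h(p))z^m,
\]
where $d_0=1$ and the $d_m$ are rational with poles only at Kac weights.
\end{enumerate}
\end{lm}

\begin{proof}
We use the standard sewing construction \cite{BPZ84,DMS97}. Let $\phi_1,\phi_a$ denote primary fields of weights $h_1,h_a$. Let $L_{-I}v_h$ run through a basis of the Verma module, with inverse Gram matrix $\mathsf G^{IJ}(h)$, and let $L_I=L_{-I}^*$. Set
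\begin{align*}
\mc I_h&=\sum\bk{h_2|\phi_1(1)L_{-I}|h}\,\mathsf G^{IJ}(h)\,\bk{h|L_J\psi(y)\phi_a(z)|h_2},\\
\mc O_\lambda&=\sum\bk{h_2|\phi_1(1)\psi(y)L_{-I}|h^+}\,\mathsf G^{IJ}(h^+)\,\bk{h^+|L_J\phi_a(z)|h_2}.
\end{align*}
The matrix elements are defined by the Ward identities from those with $I=J=\emptyset$. For the factors containing $\psi$, the latter are given by solutions $\chi_0,\varphi_0$ of the hypergeometric BPZ equations. The sums satisfy the five-point Ward identities, and the null descendant of $\psi$ vanishes in every term. So they solve $\mc P=0$.

Take $\chi_0(u)\sim(u-1)^e$. The operators $\mc L_n$ in the variables $y,z$ preserve the exponent $e$ at $y=z$. They act on the leading coefficient as on one field of weight $h_\psi+h_a+e=h_1$. This gives (a).

Recall Gauss' connection formula in this setting. Consider a solution with exponent $\beta(Q/2-\lambda_A)$ and leading coefficient $1$ at a singular point of weight $h(\lambda_A)$. Continue it along the real axis to a second one, of weight $h(\lambda_B)$. Its component with exponent $\beta(Q/2-\lambda_B)$ has leading coefficient
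\[
\mathfrak c(\lambda_A,\lambda_B,\lambda_C)=\frac{\Gamma(1-2\beta\lambda_A)\Gamma(2\beta\lambda_B)}{\prod_\pm\Gamma(\frac12-\beta\lambda_A+\beta\lambda_B\pm\beta\lambda_C)} ,
\]
where $h(\lambda_C)$ is the third weight. (Exponents at $\infty$ are shifted by $2h_\psi$.) So the component of $\chi_0$ behaving as $u^{h-h^+-h_\psi}$ at $\infty$ has coefficient $\mathfrak c(\lambda_1-\beta/2,\lambda,\lambda_2)$. We take $\varphi_0$ asymptotic at $0$ to this coefficient times $y^{h-h^+-h_\psi}$.

The Ward operators of total level $n$ raise the degree at $u=\infty$ by at most $n$. Those of level $m$ lower the degree at $y=0$ by at most $m$. So $\mc O_\lambda$ and the corresponding component of $\mc I_h$ are double series as in (b), with the same leading term. In the recursion imposed by $\mc P$, the coefficient of $b_{mn}$ is
\[
\beta^{-2}(n-m)(n-m+2\beta\lambda)+n .
\]
For $(m,n)\neq(0,0)$ this is nonzero outside a countable set of $\lambda$. So the two series agree, which proves (b).

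As in (a), the coefficient in (c) is a multiple of a four-point block, with internal weight $h^+$ and external weights independent of $\lambda$. This block is $z^{-h_a-h_2}E_{\lambda+\beta/2}$. The multiple is
\[
\mathfrak c(\lambda_1-\beta/2,\lambda,\lambda_2)\,\mathfrak c(-\lambda-\beta/2,\lambda_1,\lambda_2)=\Gamma(\delta)\Gamma(2\beta\lambda_1)\,k(\lambda).\qedhere
\]
\end{proof}

\subsection{The relation}

Put
\[
T_h=k(\lambda)E_{\lambda+\beta/2}+k(-\lambda)E_{-\lambda+\beta/2}.
\]
A superscript $N$ on a series in $z$ denotes truncation at level $N$. Contours are always chosen to avoid the poles of the finitely many terms involved.

\begin{pp}\label{relation}
Let $\Gamma$ be a finite union of contours within distance $1$ of $[0,N]$. Let $g$ be continuous on $\Gamma$, and suppose that
\begin{equation}\label{represent}
\oint_\Gamma g(h)e^{-sh}c_n(h)\,dh=\int_{[0,N]}e^{-sh}c_n(h)\,d\mu(h)\qquad(n\leq N,\ s\in\mathbb C).
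\end{equation}
If $N$ is large enough, then $\oint_\Gamma g(h)T_h^N(z)\,dh=O(z^{N/4})$ as $z\downarrow0$.
\end{pp}

\begin{proof}
Put $\mc I=\oint g\,\mc I_h^N\,dh$ and $\mc O=\oint g\,(\mc O^N_\lambda+\mc O^N_{-\lambda})\,dh$. Choose a smooth cutoff $\vartheta(\tau)$ with derivatives bounded independently of $S$. It equals $1$ while $t\leq S/2$, and $0$ once $t$ has passed $S/2+1$. We estimate
\[
G=\Psi-\vartheta\mc I-(1-\vartheta)\mc O\quad\text{on }\mc T .
\]

Step 1. By \eqref{crossing} and \eqref{represent}, $\mc G-\oint g\mc F_h^N\,dh$ comes from a part of $\sigma_\mu$ supported in $[N,\infty)$. So it is $O(|z|^{N-C})$ for $\re s\geq1$. Also $\mc Q(t^{-e}\mc I)=O(|z|^{N-C})$ for $|t|<1$. By lemmas \ref{formal}(a) and \ref{fuchs}, the Cauchy data of $G$ at $t_0$ are $O(e^{-(7N/8-C)S})$.

Step 2. On $\Gamma$ we have $\re h\geq-1$, $|\im h|\leq1$ and $|h-h^\pm|\leq C\sqrt N$. The prefactors in lemma \ref{formal}(b) equal
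\[
z^{h-h_a-h_2-h_\psi}e^{(h-h^\pm-h_\psi)t},
\]
so they are $O(e^{C\sqrt NS})$ on $\mc T$.

After multiplication by $(1-y)^2$, the operator \eqref{heat} is a polynomial in $y$ at fixed $z/y$. So it sends $\mc I$ to finitely many terms, each $O(|y|^Ne^{C\sqrt NS})$ on the support of $\vartheta$. Symmetrically, it sends $\mc O$ to $O(|z/y|^Ne^{C\sqrt NS})$ on the support of $1-\vartheta$. Where both are used, lemma \ref{formal}(b) shows that $\mc I-\mc O$ and its derivatives are $O((|y|^N+|z/y|^N)e^{C\sqrt NS})$.

Now $|y|\leq Ce^{-3S/8}$ on the support of $\vartheta$, and $|z/y|\leq Ce^{-S/2}$ on the support of $1-\vartheta$. Hence $y^2\mc PG=O(e^{-(3N/8-C\sqrt N)S})$. By lemma \ref{tube}, $G$ satisfies a bound of the same form.

Step 3. Take $s=S$ and $y$ on the circle. One turn multiplies $\Psi$ by $e^{2\pi ie_+}$, and $e_+-e_-=2\beta\lambda_1\notin\mathbb Z$. Comparing the two turns shows that the part of $\mc O$ with exponent $e_-$ is $O(z^{3N/8-C\sqrt N})$, uniformly on the circle. Extract its leading coefficient by Cauchy's formula, and apply lemma \ref{formal}(c).
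\end{proof}

\section{Determination of the spectral measure}

\subsection{Meromorphic continuation}

\begin{pp}\label{mero}
There is an even meromorphic function $r$ on $\mathbb C$, without poles on $i\mathbb R$, such that $\mu$ is the sum of a locally finite family of atoms and the image of $r(iP)\,dP/2\pi$, $P>0$, under $P\mapsto h(iP)$. For both $\beta=b$ and $\beta=b^{-1}$, the function
\[
\omega(p)=r(p-\beta/2)\,k(p-\beta/2)
\]
is odd.
\end{pp}

\begin{proof}
Let $d$ be the largest order of a pole at $0$ among $c_0,\dots,c_N$. Since $\sigma_\mu$ is locally finite, $h^{-d}$ is $\mu$-integrable near $0$. Put
\[
m(\lambda)=h^d\int_{[0,N]}\frac{d\mu(h')}{h'^d\,(h-h')},\qquad h=h(\lambda).
\]
This differs from the Stieltjes transform of $\mu|_{[0,N]}$ by a polynomial in $h$. Condition \eqref{represent} holds for $g=m/2\pi i$ on a thin contour around $[0,N]$. Lift this contour to a closed curve $\wtd\Gamma$ in the $\lambda$-plane, and put $Y(\lambda)=\lambda k(\lambda)m(\lambda)$. Proposition \ref{relation} becomes
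\[
\oint_{\wtd\Gamma}Y(\lambda)E^N_{\lambda+\beta/2}(z)\,d\lambda=O(z^{N/4}).
\]

Step 1. For $\re w\ll0$ put
\[
C_j(w)=\oint_{\wtd\Gamma}\frac{Y(\lambda)d_j(h^+)}{h^+-w}\,d\lambda .
\]
Integrating the relation against $z^{-w-1}dz$ over $(0,1)$ shows that $\sum_{j\leq N}C_j(w-j)$ extends holomorphically to $\re w<N/4$. Each $C_j-d_jC_0$ is a rational function. Proceeding one unit strip at a time, we find that $C_0$ extends meromorphically to $\re w<N/4$.

Step 2. Put $Z(v)=\frac1{2\pi i}\oint_{\wtd\Gamma}Y(\lambda)(v-\lambda)^{-1}d\lambda$ outside $\wtd\Gamma$. By Cauchy's formula, $Z-Y$ extends meromorphically to $\mathbb C$. For large positive $p$, partial fractions give
\[
p\,C_0(h(p))=\pi i\big(Z(p-\beta/2)-Z(-p-\beta/2)\big).
\]
Hence
\begin{equation}\label{Theta}
(p-\tfrac\beta2)k(p-\tfrac\beta2)\,m(p-\tfrac\beta2)+(p+\tfrac\beta2)k(-p-\tfrac\beta2)\,m(p+\tfrac\beta2)
\end{equation}
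extends to an odd meromorphic function on $\{\re h(p)<N/4\}$.

Since $\re\beta>0$, formula \eqref{Theta} continues $m$ from the half-plane $\re\lambda>Q/2$ to the left, in steps of $\beta$. Given $L$, for large $N$ we obtain a meromorphic continuation $\hat m$ to $\{\re\lambda>-L,\ |\im\lambda|<L\}$. Set
\[
r(\lambda)=-2\lambda\big(\hat m(\lambda)-\hat m(-\lambda)\big).
\]
Increasing $N$ changes $m$ by an even function that is holomorphic on a large disc. So $r$ is independent of $N$ and is defined on $\mathbb C$. The oddness of \eqref{Theta} is exactly the oddness of $\omega$.

Step 3. The function $\hat m$ agrees with $m$ on the right half-plane minus $(0,Q/2]$. By Stieltjes inversion, $\mu$ consists of finitely many atoms on $[0,Q^2/4)$. On $[Q^2/4,\infty)$ it has density $r(iP)/2\pi$ in the variable $P$, apart from possible atoms at the poles of $\hat m$. This density is locally integrable, so $r$ has no poles on $i\mathbb R$.
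\end{proof}

\subsection{The atoms}

In this section $\beta=b$. Put $\lambda_*=\lambda_1+\lambda_2-Q/2$ and $\eta_j=\lambda_*-jb$. Let $\Lambda=\{\eta_0,\dots,\eta_J\}$ be the set, possibly empty, of those $\eta_j$ with $j\geq0$ and positive real part. If $\Lambda$ is nonempty, then $\lambda_1,\lambda_2$ are real and $\Lambda\subset(0,Q/2)$. If $|b|=1$, then $\re b=Q/2$, so $\Lambda$ has at most one element.

By \eqref{k}, the only possible zero of $k$ with $\re\lambda\geq0$ is $\lambda_*$, and the only pole there is the simple pole at $0$. By genericity, $k$ has no zero on $i\mathbb R$, each $k(-\eta_j)$ is finite and nonzero, and no $h(\eta_j\pm b/2)$ is a Kac weight.

\begin{pp}\label{atoms}
All atoms of $\mu$ lie in $h(\Lambda)$, and $r(0)=0$. In the strip $|\re p|\leq\re b/2$, the function $\omega$ has at most simple poles at $\pm(\eta_J-b/2)$, and it has no poles there if $\Lambda$ is empty. The masses $\mu_j=\mu(\{h(\eta_j)\})$ satisfy
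\begin{equation}\label{chain}
\mu_jk(-\eta_j)+\mu_{j+1}k(\eta_{j+1})=0\quad(j<J),\qquad \mu_Jk(-\eta_J)+\Res_{\eta_J-b/2}\omega=0 .
\end{equation}
\end{pp}

\begin{proof}
Step 1. Apply proposition \ref{relation} with a new contour. Around each atom $h'<Q^2/4$ take a small circle, with $g=\mu(\{h'\})/(2\pi i(h-h'))$. Around $[Q^2/4,N]$ take a thin contour, with $2\pi ig$ the Stieltjes transform of the remaining part of $\mu|_{[0,N]}$.

The function $T^N_h$ is holomorphic near $[Q^2/4,N]$. Indeed, Kac weights $h(p)$ have $|\re p|\geq Q/2$, and the pole of $k$ at $0$ cancels in $T_h$. The continuous part of $\mu$ therefore contributes
\[
\frac1{2\pi i}\ \mathrm{p.v.}\!\int\omega(p)E_p^N\,dp
\]
along a segment of the line $\re p=\re b/2$. The integrand is odd. Join this segment to its negative by two short arcs, on which the integrand is $O(z^{N-C\sqrt N})$. Apply the residue theorem and let $N\to\infty$. We obtain
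\begin{equation}\label{discrete}
\sum_{\text{atoms}}\mu(\{h\})T_h+\frac12\sum_{|\re p|<\re b/2}\Res_p(\omega E)+\frac12\,r(0)(\Res_0k)\,E_{b/2}=0 .
\end{equation}
This is an identity of formal series in the $z^w(\log z)^j$, with finitely many terms in each half-plane $\re w<L$. If $T_h$ has a pole at an atom, it is replaced by its constant Laurent coefficient.

The series $E_p$ and their derivatives with respect to $h(p)$, at distinct non-Kac values of $h(p)$, have distinct leading terms. So they are linearly independent, also for such infinite sums.

Step 2. Suppose that $\lambda^0\in(0,Q/2)$ is the largest positive number outside $\Lambda$ for which $h(\lambda^0)$ is an atom. Put $w=h(\lambda^0+b/2)$. Atoms in $h(\Lambda)$ contribute multiples of series $E_p$ with $h(p)\neq w$.

If $b$ is real, all the remaining terms of \eqref{discrete} together are $\mu(\{h(\lambda^0)\})k(\lambda^0)z^w$ plus terms whose exponents have larger real part. This is true even if $T_h$ has a pole at $h(\lambda^0)$, since that pole affects only higher exponents. Comparing exponents from the lowest one upward gives $k(\lambda^0)=0$.

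If $|b|=1$, then $T_h$ has no pole for real $0<\lambda<Q/2$. The value $w$ occurs only once in \eqref{discrete}, because $\re(\lambda^0+b/2)>\re b/2$ and $\lambda^0+b$ is not real. Linear independence again gives $k(\lambda^0)=0$.

In both cases $\lambda^0=\lambda_*\in\Lambda$, a contradiction.

Step 3. Now no Kac weight occurs in \eqref{discrete}. Terms with $|\re p|=\re b/2$ come only from atoms with $\lambda\in i\mathbb R$ and from the last summand. An atom with $\lambda\neq0$ would give an uncancelled multiple of $k(\lambda)E_{\lambda+b/2}$. An atom with $\lambda=0$ would give an uncancelled derivative of $E$ at $b/2$. So there are no such atoms, and then $r(0)=0$. In particular $\omega$ has no poles on the boundary of the strip.

Among the points $\eta_j\pm b/2$, only $\eta_J-b/2$ lies in the open strip. Also $E_{-\eta_j+b/2}=E_{\eta_{j+1}+b/2}$. Comparing the remaining coefficients gives the assertion about poles and \eqref{chain}.
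\end{proof}

\subsection{The density}

Let $\Gamma_b$ be the double Gamma function. It is symmetric in $b,b^{-1}$ and has no zeros. Its poles are at $-mb-nb^{-1}$ for $m,n\geq0$. For our values of $b$ it commutes with complex conjugation, and
\[
\Gamma_b(x+\beta)=\sqrt{2\pi}\,\beta^{\beta x-1/2}\,\Gamma(\beta x)^{-1}\,\Gamma_b(x).
\]
Define
\[
\nu(\lambda)=\frac{\prod_{\pm,\pm,\pm}\Gamma_b(Q/2\pm\lambda_1\pm\lambda_2\pm\lambda)}{\Gamma_b(2\lambda)\Gamma_b(-2\lambda)},\qquad\rho_j=\Res_{\eta_j}\nu .
\]
Let $\nu^\#$ be the image of $\nu(iP)\,dP/2\pi$, $P>0$, under $P\mapsto h(iP)$, plus atoms of mass $\rho_j$ at the $h(\eta_j)$, $\eta_j\in\Lambda$.

\begin{pp}\label{generic}
For generic parameters, $\mu$ is a positive multiple of $\nu^\#$.
\end{pp}

\begin{proof}
The shift equation of $\Gamma_b$ and the reflection formula of $\Gamma$ give
\begin{equation}\label{omeganu}
\omega_\nu(p):=(\nu k)(p-\beta/2)=\mathrm{const}\cdot\frac{\prod_{\pm,\pm,\pm}\Gamma_b(Q/2+\beta/2\pm\lambda_1\pm\lambda_2\pm p)}{\sin(2\pi\beta p)\,\Gamma_b(2p)\Gamma_b(-2p)} .
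\end{equation}
This is odd. By proposition \ref{mero}, $r/\nu$ is even about both $0$ and $-\beta/2$. So it has the periods $b$ and $b^{-1}$. If $b$ is real, these are incommensurable, and $r/\nu$ is constant.

If $|b|=1$, then $r/\nu$ is an elliptic function. Take $\beta=b$ and consider the strip $|\re p|\leq Q/4$, whose width is $\re b$. By \eqref{omeganu}, the only zeros of $\omega_\nu$ there are simple zeros at $0$ and $\pm b/2$. The function $\omega$ vanishes at $0$, since it is odd and regular there. It vanishes at $\pm b/2$, since $r$ is even with $r(0)=0$ and $k$ has a simple pole at $0$. Its only possible poles are the simple ones at $\pm(\eta_0-b/2)$, where $\omega_\nu$ also has poles. So $\omega/\omega_\nu$ is holomorphic on the strip. Hence $r/\nu$ has no poles and is constant.

Thus $r=C_0\nu$ in both cases. With $\beta=b$, the oddness of $\omega_\nu$ gives
\[
\Res_{\eta_j-b/2}\omega_\nu=\Res_{b/2-\eta_j}\omega_\nu=-k(-\eta_j)\rho_j .
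\]
For $j<J$ the left side is also $k(\eta_{j+1})\rho_{j+1}$. So the numbers $C_0\rho_j$ solve \eqref{chain}. That system has a unique solution, so $\mu=C_0\nu^\#$. Finally $C_0>0$, since $\mu\neq0$ and $\nu(iP)>0$ for $P>0$.
\end{proof}

\subsection{Proofs of the main results}\label{final}

\begin{proof}[Proof of theorem \ref{main}]
We first extend $\nu^\#$ continuously to all parameters. For $P>0$,
\[
\nu(iP)=|\Gamma_b(2iP)|^{-2}\prod_{\pm,\pm}|\Gamma_b(Q/2\pm\lambda_1\pm\lambda_2+iP)|^2
\]
is positive and continuous in the parameters. Only the factor $\Gamma_b(-\lambda_*+iP)$ can approach a pole. That pole is simple and occurs at $P=0$, where $\Gamma_b(2iP)^{-1}$ vanishes. So the density is locally uniformly bounded.

Next consider $\rho_j$ for generic parameters. The factor $\Gamma_b(\lambda-\lambda_*)$ has a simple pole at $\eta_j$. Its residue stays continuous and nonzero, since $j=0$ or $jb<Q/2\leq b^{-1}$. By the shift equation, $\Gamma_b(-\lambda_*-\eta_j)/\Gamma_b(-2\eta_j)$ is a nonvanishing continuous factor times
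\[
\prod_{i=j}^{2j-1}\Gamma\big(b(ib-2\lambda_*)\big),
\]
and these arguments lie in $(-1,0)$ whenever $\eta_j\geq0$. All the other factors of $\nu$ have positive arguments. So $\rho_j$ extends continuously to all parameters with $\eta_j>0$, and it is nonzero there. It tends to $0$ as $\eta_j\to0$, because of the factor $\Gamma_b(2\eta_j)^{-1}$.

With these masses, $\nu^\#$ depends continuously on the parameters in the vague topology. Its support is locally uniformly bounded away from $h=0$, since $\re\lambda_*<Q/2$. Hence $\sigma_{\nu^\#}$ is vaguely continuous too.

Approximate the given parameters by a generic sequence. The functions $\mc G$ converge on $(0,1)$. By \eqref{laplace}, \eqref{crossing} and the continuity theorem for Laplace transforms, the measures $\sigma_\mu$ converge vaguely. The limits $\sigma_\mu$ and $\sigma_{\nu^\#}$ are both nonzero and locally finite. So the constants of proposition \ref{generic} converge to some $C_0\in(0,\infty)$, and $\sigma_\mu=C_0\sigma_{\nu^\#}$. By section \ref{direct}, $\mu=C_0\nu^\#$.

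Thus $\mu$ is equivalent to Lebesgue measure on $[Q^2/4,\infty)$ plus one atom at each $h(\eta_j)$, $\eta_j\in\Lambda$. We have $Q^2/4=(c-1)/24$ and $Q/2-\eta_j=\alpha_1+\alpha_2+jb$. For $c\leq25$ only $j=0$ can occur. Theorem \ref{reduction} finishes the proof.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
The first assertion is theorem \ref{main}(a). Suppose that there is a braided equivalence between the categories for $c,c'\in(1,25]$. A non-vacuum irreducible module has $h<Q^2/4$ exactly when its product with some non-vacuum irreducible module has an irreducible submodule. So the equivalence induces a bijection $(0,Q/2)\to(0,Q'/2)$ on the labels $\alpha$.

By theorem \ref{main}(a) this bijection is additive wherever sums are defined. It is therefore increasing, and equals $\alpha\mapsto Q'\alpha/Q$. For $0<\alpha<Q/4$, the braiding acts on $\mc H[2\alpha]\subset\mc H[\alpha]\boxtimes\mc H[\alpha]$ as $e^{-2\pi i\alpha^2}$. Comparing these scalars for small $\alpha$ gives $Q=Q'$.
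\end{proof}

\end{document}
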